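\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\supp}{supp}

\title{Spread packing theorem with an application to\\ decompositions of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a packing version of the fractional Kahn--Kalai theorem. Given $t$ distributions which are $q$-spread, a $p$-random set contains pairwise disjoint sets, one from the support of each, provided that $p$ is slightly larger than the expected load on every element and larger than $q\sqrt t$ by a polylogarithmic factor. As an application, we show that any graphs with at most $n$ vertices, maximum degree at most $\Delta$ and at most $(1-\eps)p\binom n2$ edges in total pack into $G(n,p)$ with high probability, as soon as $p \ge K n^{-2/(\Delta+2)}\log^5 n$. The exponent of $n$ is best possible. This carries the packing theorem of Kim, K\"uhn, Osthus, and Tyomkyn from dense to sparse random graphs. We obtain the corresponding result for every value of the $2$-density, and for hypergraphs.
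\end{abstract}

\section{Introduction}

Let $X$ be a finite set, and let $X_p$ be the random subset which contains each element independently with probability $p$. For a distribution $\mu$ on subsets of $X$ and $T \subseteq X$, we write
$$
    \mu[T] = \Pr_{A \sim \mu}[T \subseteq A],
$$
and we shorten $\mu[\{x\}]$ to $\mu[x]$.

\begin{definition}
A distribution $\mu$ on subsets of $X$ is \emph{$q$-spread} if $\mu[T] \le q^{|T|}$ for all $T \subseteq X$. A random injection $\phi$ is \emph{$q$-vertex-spread} if, for every $a$, any $a$ distinct points receive prescribed images with probability at most $q^a$.
\end{definition}

Frankston, Kahn, Narayanan, and Park \cite{FKNP} proved that if $\mu$ is $q$-spread, then $X_p$ is likely to contain a set from $\supp \mu$ for some $p = O(q \log |X|)$. The full Kahn--Kalai conjecture was then settled by Park and Pham \cite{PP}. Vertex-spread embeddings, defined by Pham, Sah, Sawhney, and Simkin \cite{PSSS}, are a rich source of spread distributions. The spread blow-up lemma of Nenadov and Pham \cite{NP} provides them for bounded-degree graphs in super-regular pairs; see also \cite{ABKN,KMP}. Together, these results find one copy of a spanning graph in a sparse random host.

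Much more is true in dense hosts. By the blow-up lemma for approximate decompositions of Kim, K\"uhn, Osthus, and Tyomkyn \cite{KKOT}, almost all edges of a dense quasirandom graph can be covered by edge-disjoint copies of any given bounded-degree graphs. Spread distributions do not seem suited to results of this kind. The obvious way to find $t$ disjoint sets is to split $X_p$ into $t$ parts and find one set in each. This needs $p$ of order $qt\log|X|$ and leaves almost all of $X_p$ unused. Our main result removes this waste.

\begin{thm}[Spread Packing Theorem] \label{thm:pack}
There is a constant $K$ with the following property. Let $|X| = N \ge K$, and let $\mu_1, \ldots, \mu_t$ be $q$-spread distributions on non-empty subsets of $X$. Suppose that $\eps, p \in (0,1]$ satisfy
\begin{itemize}
    \item $\sum_{i=1}^t \mu_i[x] \le (1-\eps)p$ for every $x \in X$, and
    \item $p \ge K \eps^{-4} q \sqrt{t}\, \log^2 N$.
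\end{itemize}
Then, with probability at least $1 - N^{-2}$, the set $X_p$ contains pairwise disjoint sets $A_1, \ldots, A_t$ with $A_i \in \supp \mu_i$.
\end{thm}

We call $\sum_i \mu_i[x]$ the \emph{load} on $x$. If all loads are equal and each $\mu_i$ lives on sets of one size, then the first condition only asks that the sets $A_i$ fit into $X_p$ with a little room to spare. The factor $\sqrt t$ in the second condition is also needed. To see this, split $X$ into $N/2$ pairs and let each $\mu_i$ be uniform on them. Then $q = \sqrt{2/N}$ and the load is only $tq^2$, while the expected number of pairs inside $X_p$ is $(p/q)^2$.

For symmetric families, Theorem \ref{thm:pack} turns a threshold into a decomposition. Let $\mc A$ be a family of $h$-element sets which is invariant under a transitive permutation group of $X$, and suppose that $X_q$ contains a member of $\mc A$ with probability at least $1/2$. Condition on this event and pick such a member uniformly at random. The resulting distribution is $2q$-spread and has $\mu[x] = h/N$. Hence $X_p$ is likely to contain $\lfloor (1-\eps)pN/h \rfloor$ disjoint members once $p \ge 4K^2\eps^{-8} q^2 (N/h) \log^4 N$. For instance, the threshold for Steiner triple systems is $O(\log n/n)$ \cite{JP,Keevash}. It follows that, for $n \equiv 1,3 \pmod 6$ and $p \gg \log^6 n/n$, almost all triples of the random $3$-graph can be covered by disjoint Steiner triple systems.

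The proof of Theorem \ref{thm:pack} rests on recycling randomness. Suppose we take from a random set the first member of a list which it contains. This can only lower the conditional probabilities of the other elements, and on average it lowers the probability of $x$ by at most the probability that $x$ is taken. Over many independent random sets these losses are concentrated, so the union of the sets still contains a binomial random set of almost the full density. The closest earlier ideas we know of are the online sprinkling of Ferber and Vu \cite{FV} and the coupling of Riordan \cite{Riordan}, both of which also keep track of what a search reveals about a random hypergraph.

Our main application concerns packings in the binomial random $k$-graph $G^{(k)}(n,p)$, where $k \ge 2$. For a $k$-graph $H$, let $m(H)$ be the least $m \ge 1/(k-1)$ such that
$$
    e(F) - 1 \le m\,(v(F) - k)
$$
for every connected $F \subseteq H$ with at least one edge. For graphs this is the usual $2$-density.

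\begin{thm} \label{thm:random}
For every $k \ge 2$ there is $K$ such that the following holds for all $n \ge K$. Let $H_1, \ldots, H_s$ be $k$-graphs, each with at most $n$ vertices, maximum degree at most $\Delta$, and $m(H_i) \le m$. Suppose that $\eps, p \in (0,1]$ satisfy
$$
    \sum_{i=1}^s e(H_i) \le (1-\eps)\, p \binom nk \qquad \text{and} \qquad p \ge K \eps^{-8} \Delta^6\, n^{-1/m} \log^5 n.
$$
Then $G^{(k)}(n,p)$ contains pairwise edge-disjoint copies of $H_1, \ldots, H_s$ with probability at least $1 - 1/n$.
\end{thm}

The $H_i$ may be spanning, and $\eps$, $\Delta$ and $m$ may depend on $n$. The exponent $1/m$ cannot be improved. Indeed, fix a connected $F$ with at least two edges. If $p \ll n^{-1/m(F)}$, then the expected number of edges which lie in a copy of $F$ is $o(pn^k)$, which rules out an approximate decomposition into $F$-factors. For fixed $\eps$, we single out three cases.
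\begin{itemize}
    \item Graphs of maximum degree at most a fixed $\Delta$ have $m(H) \le (\Delta+2)/2$. So they pack for $p \gg n^{-2/(\Delta+2)} \log^5 n$, and $K_{\Delta+1}$-factors show that this exponent is optimal for $\Delta \ge 2$.
    \item The $r$-th power of a Hamilton cycle has $m(H) = r + O(1/n)$. So $G(n,p)$ has an approximate decomposition into such powers for $p \gg n^{-1/r}\log^5 n$. Even a single copy requires $p = \Omega(n^{-1/r})$.
    \item A tight Hamilton cycle has $m(H) = 1 + O(1/n)$. So $G^{(k)}(n,p)$ has an approximate decomposition into tight Hamilton cycles for $p \gg \log^5 n/n$. Even a single copy requires $p = \Omega(1/n)$.
\end{itemize}

For constant $p$, $\eps$ and $\Delta$, the packing in Theorem \ref{thm:random} is due to \cite{KKOT} for graphs and to Ehard and Joos \cite{EJ} for hypergraphs. Allen, B\"ottcher, Hladk\'y, and Piguet \cite{ABHP} pack degenerate graphs of large maximum degree into dense hosts. In sparse random hosts, to our knowledge, only particular families have been treated. These include Hamilton cycles, where exact results are known \cite{KKO,KS}, perfect matchings in hypergraphs \cite{FV}, and tight Hamilton cycles for $p \ge n^{-c}$ with a small $c > 0$ \cite{BF,FKL}. Ferber and Samotij \cite{FS} packed spanning trees of maximum degree up to $(np)^{1/6}/\log^6 n$, a result which is contained in the case $m = 1$ of Theorem \ref{thm:random}. The $2$-density also appears in recent work on universality \cite{Univ}, which concerns single copies.

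We also obtain a packing version of the spread blow-up lemma. Recall that a pair of disjoint vertex sets of size $\ell$ is \emph{$(\xi,\delta)$-super-regular} if it is $\xi$-regular in the sense of Szemer\'edi and every vertex has at least $\delta \ell$ neighbors on the other side. We write $G_p$ for $E(G)_p$.

\begin{thm} \label{thm:blowup}
For all $r, \Delta \in \mathbb N$ and $\delta, \alpha > 0$ there are $\xi, \beta, c, K > 0$ such that the following holds for $n = r\ell \ge K$.
\begin{itemize}
    \item Let $R$ be a graph on $[r]$. Let $G$ be a graph on the union of disjoint sets $V_1, \ldots, V_r$ of size $\ell$, in which $(V_a,V_b)$ is $(\xi,\delta)$-super-regular whenever $ab \in R$.
    \item For $i \in [s]$, let $H_i$ be a graph with maximum degree at most $\Delta$ and $m(H_i) \le m$, and let $h_i \colon H_i \to R$ be a homomorphism with fibers of size at most $\ell$. Each $v \in V(H_i)$ has a target set $U_{i,v} \subseteq V_{h_i(v)}$ of size at least $\alpha \ell$, which equals $V_{h_i(v)}$ for all but at most $\beta \ell$ vertices $v$.
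\end{itemize}
If $K n^{-1/m}\log^5 n \le p \le 1$ and $s \le cpn$, then with probability at least $1-1/n$ there are edge-disjoint embeddings $\phi_i \colon H_i \hookrightarrow G_p$ with $\phi_i(v) \in U_{i,v}$ for all $i$ and $v$.
\end{thm}

When each $H_i$ has $\Omega(n)$ edges, the bound on $s$ is optimal up to the value of $c$. We do not obtain the best $c$ here. By Lemma \ref{lem:robust} below, this would require only a spread blow-up lemma which uses the edges of $G$ almost equally often. We have also not tried to optimize the logarithmic factors, and finding their true order remains open.

\section{Proof of the spread packing theorem}

Throughout this section $|X| = N$ is large and $L = \log N$. All logarithms are natural. We fix a linear order on $X$ and write $W_{<x}$ for the set of elements of $W$ which precede $x$.

The sets $A_i$ are selected in batches by the algorithm of Section \ref{sec:algo}. It maintains a binomial random subset of $X_p$, the pool, which is independent of all selections made so far. Each batch lowers the density of the pool by little more than the load of that batch.

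\subsection{Preliminaries}

We use the theorem of \cite{FKNP} with the error bound proved by Bell \cite{Bell}.

\begin{thm} \label{thm:kk}
There is a constant $K_0$ such that, if $\mu$ is $q$-spread and $K_0 q L \le p \le 1$, then $X_p$ contains a member of $\supp\mu$ with probability at least $1 - N^{-10}$.
\end{thm}

If $\eta \in (0,1]$ and $Y$ takes values in $[0,1]$, then
\begin{equation} \label{eq:mgf}
    \log \E e^{\eta Y} \le (e^\eta - 1)\,\E Y \le \eta(1+\eta)\,\E Y.
\end{equation}
Applying this conditionally and using Markov's inequality gives the following form of Chernoff's bound.

\begin{lem} \label{lem:chernoff}
Let $Y_1, \ldots, Y_t \in [0,b]$ be adapted to a filtration $(\mc F_i)$, and suppose that $\E[Y_i \mid \mc F_{i-1}] \le y_i$ for some constants $y_i$. Then, for $\eta \in (0,1]$ and $a > 0$,
$$
    \Pr\Big[\sum_i Y_i > (1+\eta) \sum_i y_i + ab/\eta\Big] \le e^{-a}.
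$$
\end{lem}

A \emph{list} is a sequence $\sigma$ of distinct non-empty subsets of $X$. For $W \subseteq X$, let $\sigma(W)$ be the first entry of $\sigma$ which is contained in $W$. If there is no such entry, we say that $\sigma$ \emph{fails} on $W$ and put $\sigma(W) = \emptyset$. The next lemma is the key to the proof. It measures what $\sigma(W)$ reveals about a random $W$.

\begin{lem} \label{lem:deficit}
Let $\sigma$ be a list, let $u \in (0,1/2]$, and let $W$ be distributed as $X_u$. For $x \in X$, define the random variables
$$
    \pi(x) = \Pr\big[x \in W \mid \sigma(W),\, W_{<x}\big] \qquad \text{and} \qquad d(x) = \frac{\max\{u - \pi(x),\, 0\}}{1-u}.
$$
Then $0 \le d(x) \le 2u$ and $\E\, d(x) = \Pr[x \in \sigma(W)]$.
\end{lem}
\begin{proof}
The bounds on $d(x)$ are clear. If $x \in \sigma(W)$, then $\pi(x) = 1$. Otherwise, deleting $x$ from $W$ changes neither $\sigma(W)$ nor $W_{<x}$. So, among the outcomes with these values of $\sigma(W)$ and $W_{<x}$, deletion of $x$ maps those containing $x$ injectively to those not containing $x$. It multiplies probabilities by $(1-u)/u$, and hence $\pi(x) \le u$. In both cases
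$$
    \pi(x) = u - (1-u)\,d(x) + (1-u)\,\mathbf 1[x \in \sigma(W)].
$$
The lemma follows by taking expectations, as $\E\,\pi(x) = u$.
\end{proof}

Theorem \ref{thm:kk} does not say which member of $\supp\mu$ is found. By duality, we can make sure that no element is used much more often than it is under $\mu$.

\begin{lem} \label{lem:list}
Let $\eta \in (0,1)$, let $\mu$ be a $q$-spread distribution on non-empty sets, and suppose that $u_0 = 2K_0 qL/\eta \le 1$. There is a random list $\sigma$ with entries in $\supp\mu$ such that, for an independent $W \sim X_{u_0}$,
$$
    \Pr[\sigma \text{ fails on } W] \le N^{-10} \qquad\text{and}\qquad \Pr[x \in \sigma(W)] \le (1+\eta)\mu[x] \quad \text{for all } x \in X.
$$
\end{lem}
\begin{proof}
Consider the deterministic lists $\sigma$ with entries in $\supp\mu$ which fail with probability at most $N^{-10}$. Such lists exist by Theorem \ref{thm:kk}. Let $\mc C \subseteq \mathbb R^X$ be the convex hull of their vectors $(\Pr[x \in \sigma(W)])_{x \in X}$. If the lemma is false, then $\mc C$ contains no point which is coordinatewise at most $(1+\eta)\mu[\cdot]$. By the separation theorem, there is then a weight function $w \colon X \to [0,\infty)$ such that each of these lists satisfies
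$$
    \E\, w(\sigma(W)) > (1+\eta)\, \E_{A \sim \mu} w(A) =: \omega,
$$
where $w(A) = \sum_{x \in A} w(x)$. By Markov's inequality, the sets $A$ with $w(A) \le \omega$ have $\mu$-measure at least $\eta/2$. Conditioning $\mu$ on them gives a $(2q/\eta)$-spread distribution. By Theorem \ref{thm:kk}, a list of its support fails with probability at most $N^{-10}$. This list has $w(\sigma(W)) \le \omega$ for every $W$, a contradiction.
\end{proof}

We also have to avoid the elements which were used earlier. For $Q \subseteq X$, let $\sigma^Q$ be obtained from $\sigma$ by deleting all entries which meet $Q$, so that $\sigma^Q(W) = \sigma(W \setminus Q)$. In the setting of Lemma \ref{lem:list}, let $p \le \eta$ and $u = u_0/(1-p)$, and assume $u \le 1/2$. We call a fixed set $Q$ \emph{harmless} for $\sigma$ if, for $W \sim X_u$ independent of $\sigma$, we have $\Pr[\sigma^Q \text{ fails on } W] \le N^{-5}$ and
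\begin{equation} \label{eq:rho}
    \Pr[x \in \sigma^Q(W)] \le \rho(x) := \frac{(1+\eta)^2}{1-\eta}\,\mu[x] + \frac{12u^2L}{\eta} \qquad \text{for all } x \in X.
\end{equation}

\begin{lem} \label{lem:harmless}
A random set $Q \sim X_p$ is harmless for $\sigma$ with probability at least $1 - 2N^{-5}$.
\end{lem}
\begin{proof}
The set $W \setminus Q$ is distributed as $X_{u_0}$. By Lemma \ref{lem:list} and Markov's inequality, the first requirement is violated with probability at most $N^{-5}$.

Fix $x \in X$. For $U \subseteq X$, let $h(U) = \Pr_\sigma[x \in \sigma(U \cup \{x\})]$, and let $g(Q) = \E_W h(W \setminus Q)$. Then
$$
    \Pr[x \in \sigma^Q(W) \mid Q] \le u\, g(Q) \qquad \text{and} \qquad u_0\, \E g \le (1+\eta)\mu[x].
$$
To show that $g$ is concentrated we use a special case of Finner's inequality \cite{Finner}, which we prove directly. Let $j = \lfloor 1/u \rfloor \ge 1/(2u)$. Let $\mathbf W = (W^1, \ldots, W^j)$ be random disjoint sets, each distributed as $X_u$, independent of $Q$. Then $j g(Q) = \E_{\mathbf W} \sum_a h(W^a \setminus Q)$. For fixed $\mathbf W$, the terms of this sum depend on disjoint parts of $Q$ and so are independent. The map $f \mapsto \log \E_Q e^{f(Q)}$ is convex by H\"older's inequality. Thus Jensen's inequality and \eqref{eq:mgf} give
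$$
    \log \E_Q\, e^{\eta j g(Q)} \le \E_{\mathbf W} \sum_{a=1}^j \log \E_Q\, e^{\eta h(W^a \setminus Q)} \le \eta(1+\eta)\, j\, \E g.
$$
Hence $g(Q) \le (1+\eta)\E g + 6L/(\eta j)$ with probability at least $1 - N^{-6}$, and this implies \eqref{eq:rho} for $x$. A union bound over $x$ completes the proof.
\end{proof}

\subsection{Algorithm} \label{sec:algo}

\paragraph{Pre-processing.} Assume the hypotheses of Theorem \ref{thm:pack}, and let $\eta = \eps/20$. The sets in $\supp \mu_i$ are non-empty, so $\sum_x \mu_i[x] \ge 1$. It follows that $q \ge 1/N$ and $t \le N$. Since $p \le 1$, it also follows that $r := \lceil 1/\eta \rceil \le N$.

We first reduce to the case of small $p$. Split $X_p$ at random into $r$ disjoint sets, each distributed as $X_{p/r}$, and split $[t]$ uniformly at random into $r$ classes. By Lemma \ref{lem:chernoff} and a union bound, there is a choice of classes in which the load of each class on each element is at most
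$$
    (1+\eta)(1-20\eta)\,p/r + 3qL/\eta \le (1-10\eta)\,p/r.
$$
We pack each class into its own part of $X_p$. After renaming $p/r$ as $p$, and the size of a class as $t$, it suffices to find the sets $A_i$ with probability at least $1 - 4N^{-4}$ under the assumptions
\begin{equation} \label{eq:assume}
    p \le \eta \le 1/20, \qquad \sum_{i=1}^t \mu_i[x] \le (1-10\eta)p \ \text{ for all } x, \qquad p \ge 100\,\eta^{-2} u \sqrt t\, L.
\end{equation}
Here $u = 2K_0qL/(\eta(1-p))$ as in Lemma \ref{lem:harmless}, and the last inequality holds because $K$ is large.

Let $\sigma_i$ be the random list given by Lemma \ref{lem:list} for $\mu_i$, and define $\rho_i(x)$ by \eqref{eq:rho}. Call $P \subseteq X$ \emph{good} if it is contained in a set which is harmless for all of $\sigma_1, \ldots, \sigma_t$. For each good $P$, fix one such set $Q(P)$.

\paragraph{Batches and budgets.} For $\lambda \colon X \to [0,\infty)$, let $X[\lambda]$ be the random set which contains each $x$ independently with probability $1 - e^{-\lambda(x)}$. Taking unions of independent sets corresponds to adding these rates. We have $X_u = X[\kappa]$ with $\kappa = -\log(1-u) \le 2u$.

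Let $b = \lfloor \eta p/(2u) \rfloor$, and note that $b \ge \eta p/(4u)$ and $b\kappa \le \eta p$. Partition $[t]$ into at most $t/b + 1$ batches, each with at most $b$ indices. The \emph{budget} of a batch $J$ at an element $x$ is
$$
    D_J(x) = (1+\eta) \sum_{i \in J} \rho_i(x) + 12uL/\eta.
$$
By \eqref{eq:assume} and the inequality $(1+\eta)^3 \le (1+5\eta)(1-\eta)$,
\begin{align}
    \sum_J D_J(x) &\le (1+5\eta)(1-10\eta)p + \frac{24tu^2L}{\eta} + \Big(\frac{4tu}{\eta p} + 1\Big) \frac{12uL}{\eta} \notag \\
    &\le (1-5\eta)p + \eta p \le (1-\eta)p. \label{eq:budget}
\end{align}

\paragraph{Packing algorithm.} Let $G \sim X_p$ be the set into which we pack. The algorithm maintains a pool $R \subseteq X$, a deterministic rate function $\lambda$, and the set $P$ of used elements. Initially $R = G$, $\lambda \equiv -\log(1-p) \ge p$, and $P = \emptyset$. The \emph{record} consists of all the lists $\tau_i$ and sets $A_i$ chosen so far. We shall show that the following holds at the start of every batch.
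\begin{itemize}
    \item[(I)] The pool $R$ is distributed as $X[\lambda]$ and is independent of the record.
\end{itemize}
A batch $J$ lowers $\lambda$ by $D_J$. So by \eqref{eq:budget} we always have $\lambda \ge \eta p \ge b\kappa$. Each batch is processed in three steps.

\begin{enumerate}
    \item \textbf{Split.} Using fresh randomness, write $R = R_0 \cup \bigcup_{i \in J} W_i$, where $R_0 \sim X[\lambda - |J|\kappa]$ and the sets $W_i \sim X_u$ are independent of each other and of the record. This is possible by (I).

    \item \textbf{Select.} Go through the indices $i \in J$ in order. If $P$ is good, let $\tau_i$ be a fresh sample of $\sigma_i^{Q(P)}$. Otherwise, let $\tau_i$ be the empty list. Put $A_i = \tau_i(W_i)$ and add the elements of $A_i$ to $P$.

    \item \textbf{Recycle.} Let $\pi_i(x)$ and $d_i(x)$ be the quantities of Lemma \ref{lem:deficit} for the list $\tau_i$ and the set $W_i$. Define
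    $$
        \alpha(x) = 1 - e^{-\lambda(x) + |J|\kappa} \prod_{i \in J} (1 - \pi_i(x)) \qquad\text{and}\qquad \theta(x) = 1 - e^{-\lambda(x) + D_J(x)}.
    $$
    Form a new pool $R'$ as follows, using a fresh coin for each $x \in X$.
    \begin{itemize}
        \item If $\alpha(x) \ge \theta(x)$, put $x$ into $R'$ with probability $\theta(x)/\alpha(x)$ when $x \in R$, and leave it out when $x \notin R$.
        \item If $\alpha(x) < \theta(x)$, declare an \emph{error}, and put $x$ into $R'$ with probability $\theta(x)$ whether or not $x \in R$.
    \end{itemize}
    Replace $R$ by $R'$ and $\lambda$ by $\lambda - D_J$.
\end{enumerate}

The pool is allowed to contain used elements, since the lists $\tau_i$ ignore them. The algorithm continues after an error, which is what makes (I) hold exactly.

\subsection{Proof of correctness}

\begin{proof}[Proof of Theorem \ref{thm:pack}]
We first check the invariant, and then show that errors are rare.

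\begin{claim}
Property (I) holds at the start of every batch.
\end{claim}
\begin{proof}
It holds initially. Suppose it holds at the start of a batch $J$, and condition on the record at the end of Step 2. Each list $\tau_i$ was chosen using only the preceding record and fresh randomness. So the effect on $R_0$ and $(W_i)_{i \in J}$ is exactly to condition on the events $\tau_i(W_i) = A_i$, for $i \in J$. In particular, these sets remain independent.

Now reveal the elements of $X$ in order. Let $\mc H_x$ consist of the record, the sets $(R_0)_{<x}$ and $(W_i)_{<x}$, and the coins of the elements preceding $x$. By independence, $\Pr[x \in R \mid \mc H_x] = \alpha(x)$. In both cases of Step 3 we therefore have $\Pr[x \in R' \mid \mc H_x] = \theta(x)$. This number is deterministic, and $\mc H_x$ determines both the record and $R'_{<x}$. Hence $R'$ is distributed as $X[\lambda - D_J]$ and is independent of the record.
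\end{proof}

\begin{claim} \label{claim:error}
The probability that an error is ever declared is at most $N^{-4}$.
\end{claim}
\begin{proof}
Fix a batch $J$ and $x \in X$. We have
$$
    1 - \pi_i(x) \le (1-u)(1 + d_i(x)) \le e^{-\kappa + d_i(x)},
$$
so $1 - \alpha(x) \le \exp(-\lambda(x) + \sum_{i \in J} d_i(x))$. An error at $x$ thus requires $\sum_{i \in J} d_i(x) > D_J(x)$.

Condition on the record before the batch, and reveal the pairs $(\tau_i, W_i)$, $i \in J$, one at a time. The pair $(\tau_i,W_i)$ determines $d_i(x) \in [0,2u]$. The set $W_i$ is independent of $\tau_i$ and of the earlier pairs. By Lemma \ref{lem:deficit}, the conditional expectation of $d_i(x)$ given the earlier pairs equals the conditional probability that $x \in A_i$. This is at most $\rho_i(x)$ by \eqref{eq:rho} if the current set $P$ is good, and it is zero otherwise. Lemma \ref{lem:chernoff} with $a = 6L$ now bounds the probability of an error at $x$ by $N^{-6}$. There are at most $N^2$ choices for $J$ and $x$.
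\end{proof}

By Lemma \ref{lem:harmless}, the set $G$ is good with probability at least $1 - 2N^{-4}$. The probability that, for some $i$, the list $\tau_i$ fails on $W_i$ although $P$ is good is at most $tN^{-5} \le N^{-4}$. So, by Claim \ref{claim:error}, with probability at least $1 - 4N^{-4}$ the set $G$ is good, no such failure occurs, and no error is declared.

On this event the pool only shrinks, so $R \subseteq G$ and $P \subseteq G$ throughout. Subsets of a good set are good, so $P$ is always good and no list fails. Each $A_i$ therefore lies in $\supp\mu_i$, is contained in $G$, and is disjoint from the sets selected before it.
\end{proof}

\section{An application to decompositions of random graphs}

In this section we prove Theorems \ref{thm:random} and \ref{thm:blowup}. We take $X = \binom{[n]}{k}$ and identify $k$-graphs on $[n]$ with subsets of $X$. Applying Theorem \ref{thm:pack} with one distribution for each $H_i$ would lose a power of $n$ in general. Instead, we apply it to groups of the $H_i$, chosen so large that the spread of a group is comparable to its density.

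\paragraph{Spread of a union of copies.} For a single copy, the passage from vertex-spread to spread is standard (see \cite[Proposition 1.17]{KMP}). For many copies we first have to exclude unions which contain too many copies of some subgraph, and this is where $m(H)$ enters. The moment calculation below follows the method of Janson, Oleszkiewicz, and Ruci\'nski \cite{JOR}. We put
$$
    \rho = \Delta\, n^{-1/m} \log n,
$$
and note that $\rho n^{k-1} \ge \Delta \log n$ since $m \ge 1/(k-1)$.

\begin{lem} \label{lem:union}
For every $k \ge 2$ and $C \ge 1$ there is $M$ such that the following holds for large $n$. Let $H_1, \ldots, H_g$ be $k$-graphs with maximum degree at most $\Delta$, with $m(H_i) \le m$, and with at most $\rho n^k$ edges in total. Let $\phi_i \colon V(H_i) \to [n]$ be random injections such that $\phi_i$ is $(C/n)$-vertex-spread conditional on any outcome of $\phi_1, \ldots, \phi_{i-1}$. Then there is an event of probability at least $1 - n^{-k}$, conditional on which $A = \bigcup_i \phi_i(H_i)$ is $2M^2\Delta^2\rho$-spread.
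\end{lem}
\begin{proof}
Put $B = 3k \cdot k!$ and $M = 100kBC^k$. Let $q_0 = M\Delta\rho$ and $q_1 = M\Delta q_0$. Let $j = \lceil 2k \log n \rceil$ and $d = j\Delta$, so that $d \le 3k\Delta\log n$.

Regard the $H_i$ as vertex-disjoint, and let $\mc F$ be the set of their connected subgraphs with at least one edge. The line graphs of the $H_i$ have maximum degree at most $k\Delta$. So $\mc F$ has at most $\rho n^k (3k\Delta)^f$ members with $f$ edges. Each of these has at most $kf$ vertices and, by the definition of $m$, satisfies
\begin{equation} \label{eq:density}
    n^{v(F)} \rho^f \ge \rho n^k (\Delta \log n)^{f-1}.
\end{equation}
Suppose that $T \subseteq X$ has maximum degree at most $d$, and that the image of one edge of $F$ is prescribed. Embedding the other edges in a connected order, we see that the number $Z$ of embeddings of $F$ into $T$ is at most $k!\,(k!\,d)^{f-1}$. By \eqref{eq:density},
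\begin{equation} \label{eq:count}
    \frac{Z}{n^{v(F)} q_0^f} \le \frac{1}{\rho n^k} \Big(\frac{B}{M\Delta}\Big)^f.
\end{equation}

A \emph{piece} is a pair $(F,\psi)$, where $F \in \mc F$ and $\psi \colon V(F) \to [n]$ is an injection. We view $\psi(F)$ as a subset of $X$. For $q > 0$, $T \subseteq X$ and $x \in T$, define
$$
    w_q(F) = (C/n)^{v(F)} q^{-e(F)} \qquad\text{and}\qquad c_q(x,T) = \sum_{(F,\psi) \,:\, x \in \psi(F) \subseteq T} w_q(F).
$$
Call $T$ \emph{$q$-light} if $c_q(x,T) \le 1$ for all $x \in T$. Subsets of $q$-light sets are $q$-light.

\begin{claim} \label{claim:light}
If $T$ is $q$-light, then $\Pr[T \subseteq A] \le q^{|T|}$.
\end{claim}
\begin{proof}
Suppose $T \subseteq A$, and assign each edge of $T$ to an index $i$ for which $\phi_i(H_i)$ contains it. The components of the preimages give a collection of pieces $(F,\psi)$ whose images partition $T$. In this collection the graphs $F$ are vertex-disjoint, and each $\psi$ is a restriction of the relevant $\phi_i$. A given collection arises in this way with probability at most $\prod (C/n)^{v(F)} = q^{|T|} \prod w_q(F)$.

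It remains to see that the sum of $\prod w_q(F)$, over all collections of pieces whose images partition $T$, is at most $1$. This follows by induction on $|T|$. Indeed, the total weight of the choices for the piece covering a fixed $x \in T$ is $c_q(x,T) \le 1$, and what is left of $T$ is $q$-light.
\end{proof}

If $T$ has maximum degree at most $d$, then \eqref{eq:count} gives, for every $x \in T$,
$$
    c_{q_0}(x,T) \le \sum_{f \ge 1} \rho n^k (3k\Delta)^f \cdot f\, C^{kf} \cdot \frac{1}{\rho n^k}\Big(\frac{B}{M\Delta}\Big)^f = \sum_{f \ge 1} f \Big(\frac{3}{100}\Big)^f \le 1.
$$
So Claim \ref{claim:light} shows that
\begin{equation} \label{eq:lowdeg}
    \Pr[T \subseteq A] \le q_0^{|T|} \qquad \text{whenever $T$ has maximum degree at most $d$.}
\end{equation}
We use this to show that $A$ itself is likely to be $q_1$-light.

\begin{claim} \label{claim:step}
If $T \subseteq X$ has maximum degree at most $d$ and $x \in T$, then
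$$
    \sum_{(F,\psi) \,:\, x \in \psi(F)} w_{q_1}(F)\, q_0^{|\psi(F) \setminus T|} \le \frac13.
$$
\end{claim}
\begin{proof}
Fix $F \in \mc F$ with $f$ edges, the edge $y$ which is mapped to $x$, and the subgraph $I \ni y$ formed by the edges which are mapped into $T$. There are at most $f2^f$ choices for $y$ and $I$. The vertices outside $I$ can be placed in at most $n^{v(F) - v(I)}$ ways. So the corresponding terms sum to at most
$$
    C^{kf} \Big(\frac{q_0}{q_1}\Big)^f \prod_{I'} \frac{Z(I')}{n^{v(I')} q_0^{e(I')}}.
$$
Here $I'$ runs over the components of $I$, and $Z(I')$ counts the embeddings of $I'$ into $T$ which, if $y \in I'$, send $y$ to $x$. By \eqref{eq:count}, the factor of the component containing $y$ is at most $1/(\rho n^k)$. For any other component there are $|T| \le dn$ choices for the image of its first edge, so its factor is at most
$$
    \frac{dn}{\rho n^k} \cdot \frac{B}{M\Delta} \le \frac{3kB}{M} \le 1.
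$$
Summing over $F$, $y$ and $I$ bounds the whole sum by $\sum_{f \ge 1} f\,(6kC^k/M)^f \le 1/3$.
\end{proof}

Fix $x \in X$ and expand $c_{q_1}(x, A \cup \{x\})^j$ as a sum over $j$-tuples of pieces $(F_a,\psi_a)$ with $x \in \psi_a(F_a)$. Let $T_0 = \{x\}$ and $T_a = T_{a-1} \cup \psi_a(F_a)$. All these sets have maximum degree at most $j\Delta = d$. By \eqref{eq:lowdeg},
$$
    \Pr[T_j \setminus \{x\} \subseteq A] \le \prod_{a=1}^j q_0^{|\psi_a(F_a) \setminus T_{a-1}|}.
$$
Summing over the pieces from last to first with Claim \ref{claim:step}, we get
$$
    \E\big[c_{q_1}(x, A \cup \{x\})^j\big] \le 3^{-j} \le n^{-2k}.
$$
By Markov's inequality and a union bound over $x$, the set $A$ is $q_1$-light with probability at least $1 - n^{-k}$. Condition on this event. A non-empty set $T$ which is not $q_1$-light is now never contained in $A$. By Claim \ref{claim:light}, any other non-empty $T$ is contained in $A$ with probability at most $2q_1^{|T|} \le (2q_1)^{|T|}$.
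\end{proof}

\paragraph{Packing the groups.} We can now give a general criterion, from which both applications follow.

\begin{definition}
A set $\mc E$ of injections $V(H) \to [n]$ is \emph{$(C,\gamma,\theta)$-robust} if the following holds for every $P \subseteq X$ of maximum degree at most $\gamma n^{k-1}$. There is a $(C/n)$-vertex-spread random $\phi \in \mc E$ which always satisfies $\phi(H) \cap P = \emptyset$, and which has $\Pr[x \in \phi(H)] \le \theta$ for every $x \in X$.
\end{definition}

\begin{lem} \label{lem:robust}
For every $k \ge 2$ and $C \ge 1$ there is $K$ such that the following holds for $n \ge K$ and $\eps, p \in (0,1]$ with $p \ge K\eps^{-8}\Delta^6 n^{-1/m}\log^5 n$. Let $s \le Cpn^{k-1}$, and let $H_1, \ldots, H_s$ be $k$-graphs with maximum degree at most $\Delta$ and $m(H_i) \le m$. Suppose that $\mc E_i$ is a $(C, \eps/(\Delta\log n), \theta_i)$-robust set of injections $V(H_i) \to [n]$, where $\sum_i \theta_i \le (1-\eps)p$. Then, with probability at least $1 - 1/n$, there are $\phi_i \in \mc E_i$ such that the $\phi_i(H_i)$ are pairwise edge-disjoint subgraphs of $G^{(k)}(n,p)$.
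\end{lem}
\begin{proof}
We may assume that every $H_i$ has an edge. The hypothesis on $p$ reads $p \ge K\eps^{-8}\Delta^5\rho\log^4 n$. As $p \le 1$ and $\rho \ge n^{1-k}$, it implies $\rho \le \eps/(\Delta\log n)$ and $n^{-k} \le \eps/2$.

Partition the $H_i$ into $t \le 3C\Delta p/\rho$ groups, each with at most $\lfloor \rho n^{k-1}/\Delta \rfloor$ members. A group has at most $\rho n^k$ edges. Any union of copies of its members has maximum degree at most $\rho n^{k-1}$. We can therefore embed the members of a group one at a time, each time using the distribution given by robustness, with $P$ the union of the earlier images. This produces edge-disjoint copies, and their union $A$ contains any given $x$ with probability at most the sum of the $\theta_i$ over the group.

For the $a$-th group, let $\mu_a$ be the distribution of $A$ conditional on the event of Lemma \ref{lem:union}. Then $\mu_a$ is $q$-spread with $q = 2M^2\Delta^2\rho$, and for every $x$,
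$$
    \sum_{a=1}^t \mu_a[x] \le \frac{(1-\eps)p}{1 - n^{-k}} \le (1 - \eps/2)p.
$$
Moreover, $q\sqrt t = O_{k,C}\big(\sqrt{\Delta^5 \rho p}\,\big)$ and $\log |X| \le k\log n$. So, if $K$ is large, Theorem \ref{thm:pack} applies with $\eps/2$ in place of $\eps$. Each set in $\supp\mu_a$ is an edge-disjoint union of images $\phi_i(H_i)$ with $\phi_i \in \mc E_i$, and the lemma follows.
\end{proof}

\paragraph{Embeddings which avoid a sparse hypergraph.} To verify robustness in the complete hypergraph, we use the local lemma for random injections of Lu and Sz\'ekely \cite{LS}, together with the standard bound on the conditioned distribution (see \cite{HSS}). Let $\phi$ be a uniformly random bijection between two sets of size $n$. For a partial injection $\psi$, let $E_\psi$ be the event that $\phi$ extends $\psi$. Given a set $\mc B$ of partial injections, let $b(\psi)$ be the number of members of $\mc B$ which share a point of the domain or a point of the image with $\psi$.

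\begin{thm} \label{thm:lll}
Suppose that $z \in (0,1)$ and $\Pr[E_\psi] \le z(1-z)^{b(\psi)}$ for every $\psi \in \mc B$. Then, with positive probability, no event $E_\psi$ with $\psi \in \mc B$ occurs. Conditional on this, for every partial injection $\psi$, the probability of $E_\psi$ is at most $(1-z)^{-b(\psi)}\Pr[E_\psi]$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Delete all isolated vertices. As long as two of the $H_i$ have at most $n/2$ vertices each, replace them by their disjoint union. This preserves the hypotheses, and it suffices to pack the new family. All but at most one of its members have at least $n/(2k)$ edges, so now $s \le 1 + 2kp\binom nk/n \le 3pn^{k-1}$. Add isolated vertices so that every $H_i$ has exactly $n$ vertices.

Let $H = H_i$, and let $P \subseteq X$ have maximum degree at most $\gamma n^{k-1}$, where $\gamma = \eps/(2\Delta\log n)$. Let $\mc B$ consist of all bijections from an edge of $H$ to an edge of $P$. Each vertex of $H$, and each element of $[n]$, is involved in at most $k!\,\Delta\gamma n^k$ members of $\mc B$. Write $(n)_a = n(n-1)\cdots(n-a+1)$ and put $z = 2/(n)_k$. For a partial injection $\psi$ defined on $a$ points, we have $\Pr[E_\psi] = 1/(n)_a$ and
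$$
    (1-z)^{-b(\psi)} \le \exp\big(2z \cdot 2a\,k!\,\Delta\gamma n^k\big) = \exp\big(O_k(a\eps/\log n)\big).
$$
For $a = k$ this is at most $2$, so Theorem \ref{thm:lll} applies. Condition $\phi$ on $\phi(H) \cap P = \emptyset$. Since $(n)_a \ge (n/e)^a$, the resulting distribution is $(3/n)$-vertex-spread. It also satisfies, for every $x \in X$,
$$
    \Pr[x \in \phi(H)] \le (1+\eps/2)\, \frac{k!\, e(H)}{(n)_k} = (1+\eps/2)\, \frac{e(H)}{\binom nk} =: \theta_i.
$$
Thus the set of all bijections $V(H_i) \to [n]$ is $(3,\gamma,\theta_i)$-robust, and $\sum_i \theta_i \le (1-\eps/2)p$. The theorem follows from Lemma \ref{lem:robust}, applied with $C = 3$ and $\eps/2$.
\end{proof}

\paragraph{Super-regular pairs.} The spread blow-up lemma \cite[Lemma 2]{NP} states that, for all $r$, $\Delta$, $\delta$ and $\alpha$, there are $\xi, \beta > 0$ and $C$ with the following property. If $G$ and $H_i$ are as in Theorem \ref{thm:blowup} and $n$ is large, then there is a $(C/n)$-vertex-spread distribution on the embeddings of $H_i$ into $G$ which respect the target sets.

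\begin{proof}[Proof of Theorem \ref{thm:blowup}]
Let $2\xi$, $\beta$ and $C \ge 1$ be given by the spread blow-up lemma for $r$, $\Delta$, $\delta/2$ and $\alpha$. Put $c = 1/(2\Delta C^2)$. Identify $V(G)$ with $[n]$, and let $\mc E_i$ be the set of embeddings of $H_i$ into $G$ which respect the target sets.

Let $P$ be a graph of maximum degree at most $n/\log n$. For large $n$, every $(\xi,\delta)$-super-regular pair $(V_a,V_b)$ of $G$ is still $(2\xi,\delta/2)$-super-regular in $G \setminus P$. So there is a $(C/n)$-vertex-spread $\phi \in \mc E_i$ whose image avoids $P$. It uses any given edge with probability at most $2e(H_i)(C/n)^2 \le \Delta C^2/n =: \theta_i$, and $\sum_i \theta_i \le p/2$.

We may therefore apply Lemma \ref{lem:robust} with $k = 2$ and $\eps = 1/2$. The embeddings it provides lie in $G \cap G(n,p)$, which is distributed as $G_p$.
\end{proof}

\end{document}
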